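# Sharp Hardy–Littlewood–Sobolev inequalities on $G/P$, Ricci curvature, and Harish-Chandra's $c$-function

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and Notation
2. The kernel $\Delta^{-\lambda}$ in Lu's coordinates
3. Kernels of positive Ricci curvature
4. The norms of the intertwining operators
5. Three limiting cases
6. Appendix: Relation to star bodies

## 1. Introduction and Notation

Harish-Chandra's $c$-function is the value of an intertwining operator on the constant functions. The question behind this paper is whether it is also the norm of that operator.

Let $G$ be a complex semi-simple Lie group and $X=G/P$ a flag manifold. In [Lu], Lu found coordinates on the Schubert cells in which the Iwasawa projection and the Haar measure are both products. The integrals of Kostant's harmonic forms and the $c$-function then split into elementary factors. On the big cell, the result can be written
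$$\int_X\Delta^{-\lambda}(x,y)\,dy\;=\;c(\lambda)\;:=\;\prod_{\beta>0}\frac{(\rho,\beta)}{(\rho-\lambda,\beta)} .$$
Here $\Delta^{-\lambda}$, defined below, is the kernel of the Knapp–Stein intertwining operator $A_\lambda$ [KS]. So $c(\lambda)$ is a lower bound for the norm of $A_\lambda:L^p(X)\to L^q(X)$.

For $X=\mathbb{CP}^1$ and conjugate exponents up to the conformally invariant pair, this bound is the norm. That is the two-dimensional case of Lieb's sharp Hardy–Littlewood–Sobolev inequality [Li]. Lieb's theorem covers all spheres, and has a logarithmic form [Be], [CL] and a reversed form [DZ]. For the other groups of real rank one, see Frank and Lieb [FL] and Christ, Liu and Zhang [CLZ]. For projective spaces, convex geometry supplies related results, which are discussed in the Appendix. These proofs rest on rearrangement or on explicit spherical harmonics. Apart from projective spaces and their products, we know of no complex flag manifold for which the sharp constant had been found.

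We prove the following for **every** $G$ and **every** $P$, with $1/p+1/q=1$.

- (Theorem 4.1) Let $q$ be a positive integer and $\lambda=2\rho_P/q$, which is the $G$-invariant case. Whenever the kernel is integrable,
$$\|A_\lambda\|_{L^p\to L^q}=c(\lambda).$$
On $G/B$ this applies to all $q\ge3$, and the norm is $\big(\tfrac{q}{q-2}\big)^{\dim_{\mathbb C}G/B}$.

- (Theorem 4.1) For every real $q<0$ and $\lambda=2\rho_P/q$, the sharp reversed inequality holds:
$$\int_X f_1\,A_\lambda f_2\;\ge\;c(\lambda)\,\|f_1\|_p\|f_2\|_p\qquad(f_1,f_2\ge0).$$

- (Corollary 5.1) The sharp logarithmic Hardy–Littlewood–Sobolev inequality holds on $X$.

- (Corollary 5.2) The Blaschke–Santaló inequality holds on $X$.

- (Corollary 5.3) If $P$ is maximal and $r$ is the Fano index of $X$, then averaging over Schubert divisors is a contraction from $L^{r/(r-1)}$ to $L^r$.

Two things are not proved here. We do not obtain the first statement for non-integer $q>0$. In the $G$-invariant case we exhibit a $G$-orbit of extremals, but do not show that there are no others.

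All the results come from one principle (Theorem 3.1). If a kernel $\Phi$ is invariant under a compact real form $K$ of $G$, and the volume form $\Phi^q\,dx$ has positive Ricci curvature, then the constants are extremal. To prove this we take $n$ copies of each variable and apply Hölder's inequality to the permanent of $\Phi$. The $q$-th power of the permanent is a mixture of $K$-invariant volume forms of positive Ricci curvature. Hörmander's estimate, whose constant does not depend on $n$, then forces the $n$ points to equidistribute.

Several ideas in this argument have precedents. The link between many-particle integrals and sharp inequalities appears in the theory of point vortices [CLMP], [Ki]. Berman brought such integrals into Kähler geometry, and also studied permanents in this way [B1], [B2]. Deducing uniqueness from positivity of curvature follows Berndtsson [Bn]. Random samples, and an integrality condition like ours, occur in [APPS].

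Section 2 collects the properties of the kernel. Section 3 proves the general principle, and Section 4 applies it to $A_\lambda$. The limiting cases are in Section 5.

The notation is as follows. We take $G$ simply connected, with Iwasawa decomposition $G=KAN$, maximal torus $T\subset K$, and Borel subgroup $B=TAN$. The simple roots are $\alpha_i$, the fundamental weights are $\omega_i$, and $\rho=\sum\omega_i$. We write $\lambda(\check\beta)=2(\lambda,\beta)/(\beta,\beta)$. For $g\in G$, put $g^\dagger=(g^*)^{-1}$, so that $g\mapsto g^\dagger$ is the involution fixing $K$.

Let $P\supset B$ be parabolic and $L=K\cap P$, so $X=K/L$. Let $I$ index the simple roots outside the Levi factor of $P$. Let $2\rho_P$ be the sum of the positive roots outside the Levi factor. Then
$$2\rho_P=\sum_{i\in I}r_i\omega_i$$
with integers $r_i\ge2$. For $P=B$ all $r_i$ equal $2$. Norms on $X$ refer to the $K$-invariant probability measure $dx$. We write $\|f\|_p=(\int|f|^p)^{1/p}$ also for $0<p<1$.

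Let $V_i$ be the fundamental representation with highest weight $\omega_i$, with a $K$-invariant Hermitian product and a unit highest weight vector $v_i$. For $x=kL$, $y=k'L$ and real $\lambda=\sum_{i\in I}\lambda_i\omega_i$, set
$$\Delta_i(x,y)=|\langle kv_i,k'v_i\rangle|^2,\qquad\Delta^\lambda=\prod_{i\in I}\Delta_i^{\lambda_i},\qquad A_\lambda f(x)=\int_X\Delta^{-\lambda}(x,y)f(y)\,dy .$$

If a smooth positive volume form $\nu$ on a complex manifold is locally $e^{-\psi}$ times Lebesgue measure, its *Ricci form* is $\operatorname{Ric}(\nu)=i\partial\bar\partial\psi$.

## 2. The kernel $\Delta^{-\lambda}$ in Lu's coordinates

Fix a reduced decomposition $w_0=\sigma_{\gamma_1}\cdots\sigma_{\gamma_l}$ of the longest Weyl group element, where $l=\dim_{\mathbb C}G/B$. The roots $\beta_j=\sigma_{\gamma_l}\cdots\sigma_{\gamma_{j+1}}(\gamma_j)$ run through the positive roots. Let $\Psi_{\gamma}:SL(2,\mathbb C)\to G$ be the homomorphism attached to a simple root $\gamma$. For $z\in\mathbb C^l$ put
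$$k(z)=k_1(z_1)\cdots k_l(z_l),\qquad k_j(z_j)=\Psi_{\gamma_j}\left(\frac1{\sqrt{1+|z_j|^2}}\begin{pmatrix}iz_j&i\\ i&-i\bar z_j\end{pmatrix}\right).$$
Then $\dot w_0=k(0)$ represents $w_0$.

**Theorem 2.1** (Lu [Lu, Theorems 2.1, 2.5, 2.7 and Remark 4.4]). *There is a diffeomorphism $z\mapsto u$ from $\mathbb C^l$ to $N$ such that $u\dot w_0\in k(z)\,a(u)\,N$, where $a(u)\in A$ satisfies*
$$a(u)^{2\mu}=\prod_{j=1}^l(1+|z_j|^2)^{\mu(\check\beta_j)}$$
*for every weight $\mu$. The measure*
$$du=\prod_{j=1}^l\frac{\rho(\check\beta_j)}{\pi}\,(1+|z_j|^2)^{\rho(\check\beta_j)-1}\,d^2z_j$$
*is a Haar measure on $N$. The map $u\mapsto k(z)T$ carries $a(u)^{-4\rho}du$ to the invariant probability measure on $K/T$.*

Let $x_0=\dot w_0L$.

**Proposition 2.2.** *The measure $\Delta^{-\lambda}(x_0,y)\,dy$ is the image under $z\mapsto k(z)L$ of*
$$\prod_{j=1}^l\frac{\rho(\check\beta_j)}{\pi}\,(1+|z_j|^2)^{-1-(\rho-\lambda)(\check\beta_j)}\,d^2z_j. \tag{1}$$
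*It is finite exactly when all $\lambda_i<1$, and then $A_\lambda1=c(\lambda)$.*

**Proof.** We have $k(z)v_i=a(u)^{-\omega_i}u\dot w_0v_i$. Also $\langle u\dot w_0v_i,\dot w_0v_i\rangle=1$, because $u-1$ raises weights. Hence
$$\Delta_i(x_0,k(z)L)=\prod_{j=1}^l(1+|z_j|^2)^{-\omega_i(\check\beta_j)}, \tag{2}$$
and (1) follows from Theorem 2.1. The integral of $(1+|z|^2)^{-1-h}$ over $\mathbb C$ is $\pi/h$ for $h>0$ and is infinite otherwise. Finally, $A_\lambda1$ is constant by $K$-invariance. **Q.E.D.**

We next compute curvature. Let $\bar X$ be $X$ with the opposite complex structure. It is the flag manifold of the opposite parabolic subgroup. Let $\eta_i\ge0$ be the form on $X\times\bar X$ given locally by
$$\eta_i=i\partial\bar\partial\log\big(\|\xi\|^2\|\zeta\|^2\big),$$
where $\xi(x)$ and $\zeta(y)$ are local holomorphic lifts of the map $X\to\mathbb P(V_i)$. The anticanonical bundle of $X$ has weight $2\rho_P$, so
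$$\Omega:=\operatorname{Ric}(dx\,dy)=\sum_{i\in I}r_i\eta_i ,$$
and this is a Kähler form.

**Lemma 2.3.** *For every $\varepsilon>0$ we have $i\partial\bar\partial\log(\Delta_i+\varepsilon)\ge-\eta_i$ on $X\times\bar X$.*

**Proof.** Locally,
$$\log(\Delta_i+\varepsilon)=\log\big(|\langle\xi,\zeta\rangle|^2+\varepsilon\|\xi\|^2\|\zeta\|^2\big)-\log\big(\|\xi\|^2\|\zeta\|^2\big).$$
The argument of the first logarithm is a sum of squared moduli of holomorphic functions on $X\times\bar X$. That term is therefore plurisubharmonic. **Q.E.D.**

The Jacobian of $g\in G$ acting on $X$ is $J_g(kL)=\prod_{i\in I}\|gkv_i\|^{-2r_i}$.

**Lemma 2.4.** *If $q\lambda=2\rho_P$ and $1/p+1/q=1$, then the substitution*
$$f_1\mapsto(f_1\circ g)\,J_g^{1/p},\qquad f_2\mapsto(f_2\circ g^\dagger)\,J_{g^\dagger}^{1/p}$$
*preserves $\|f_1\|_p$, $\|f_2\|_p$ and $\int f_1A_\lambda f_2$.*

**Proof.** Since $\langle g\xi,g^\dagger\zeta\rangle=\langle\xi,\zeta\rangle$, we have
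$$\Delta^{2\rho_P}(gx,g^\dagger y)=\Delta^{2\rho_P}(x,y)\,J_g(x)\,J_{g^\dagger}(y).$$
Now change variables. **Q.E.D.**

## 3. Kernels of positive Ricci curvature

In this section $X_1,\dots,X_m$ are flag manifolds of $K$, each with an invariant complex structure. We put $M=X_1\times\dots\times X_m$, and write $dx$ for the product of the invariant probability measures. Its Ricci form $\Omega$ is the direct sum of Kähler forms $\Omega_j$ on the factors.

Let $\Phi>0$ be a smooth function on $M$, invariant under the diagonal action of $K$. Put $c=\int_M\Phi\,dx$ and
$$\Lambda(f_1,\dots,f_m)=\int_M\Phi(x)\,f_1(x_1)\cdots f_m(x_m)\,dx .$$

**Theorem 3.1.** *Let $q$ be an integer $\ge2$ or a negative real number, and let $1/p+1/q=1$. Suppose that for some $\tau>0$*
$$\operatorname{Ric}(\Phi^q\,dx)\ \ge\ \tau\,\Omega. \tag{3}$$
*Let $f_1,\dots,f_m\ge0$ be bounded measurable functions with non-zero integrals.*

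*1) If $q\ge2$, then $\Lambda(f_1,\dots,f_m)\le c\prod_j\|f_j\|_p$. If $q<0$, the opposite inequality holds.*

*2) Let $\varphi$ be a smooth real function on $X_1$ with mean zero. There are $C,s_0>0$, depending only on $\varphi$ and $\tau$, such that for $|s|\le s_0$*
$$\left(\frac{\Lambda(f_1,\dots,f_m)}{c\,\|e^{-s\varphi/q}f_1\|_p\,\|f_2\|_p\cdots\|f_m\|_p}\right)^{q}\le e^{Cs^2}. \tag{4}$$

Part 1) is the case $s=0$ of part 2). The proof needs a Poincaré inequality whose constant does not depend on the dimension.

**Lemma 3.2.** *Let $(Y,\omega)$ be a compact connected Kähler manifold, and let $\nu$ be a smooth positive probability volume form with $\operatorname{Ric}(\nu)\ge\tau\omega$, where $\tau>0$. Then every smooth real function $S$ satisfies*
$$\operatorname{Var}_\nu(S)\le\frac1\tau\int_Y|\bar\partial S|_\omega^2\,d\nu .$$

**Proof.** We use Hörmander's estimate in the following form [De, Chapter VIII, §6]. Let $E$ be a Hermitian holomorphic line bundle on $Y$ with curvature at least $\tau\omega$. Then every $\bar\partial$-closed $E$-valued form $\alpha$ of type $(\dim Y,1)$ equals $\bar\partial h$ for some $h$ with $\|h\|^2\le\tau^{-1}\|\alpha\|^2$.

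Take for $E$ the anticanonical bundle, with the metric defined by $\nu$. Its curvature is $\operatorname{Ric}(\nu)$. The $E$-valued forms of type $(\dim Y,0)$ are then the functions on $Y$, with the norm of $L^2(\nu)$. Solve $\bar\partial h=\bar\partial S$. The function $S-h$ is holomorphic, hence constant, and so $\operatorname{Var}_\nu(S)\le\int|h|^2d\nu$. **Q.E.D.**

Write a point of $M^n$ as $x=(x_{j,a})$, where $x_{j,a}\in X_j$ and $1\le a\le n$. We give $M^n$ the product Kähler form $\Omega^{(n)}$, the product measure $dx$, and the diagonal action of $K$.

Call a smooth positive probability volume form $\nu$ on $M^n$ *admissible* if it is $K$-invariant and $\operatorname{Ric}(\nu)\ge\tau\Omega^{(n)}$. For a function $\varphi$ on $X_j$, put
$$S_\varphi(x)=\sum_{a=1}^n\varphi(x_{j,a}).$$

**Lemma 3.3.** *Let $\varphi$ be a smooth real function on $X_j$ with mean zero. There are $C,s_0>0$, depending only on $\varphi$ and $\tau$, such that*
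$$\int e^{sS_\varphi}\,d\nu\le e^{Cns^2}\qquad(|s|\le s_0) \tag{5}$$
*for all $n$ and every convex combination $\nu$ of admissible measures on $M^n$.*

**Proof.** The left side is linear in $\nu$, so we may take $\nu$ admissible. Let $\psi(s)$ be the logarithm of the left side.

The law of $x_{j,a}$ under $\nu$ is $K$-invariant, so it is the invariant probability measure on $X_j$. Hence $\psi(0)=\psi'(0)=0$.

Choose $s_0$ so that $\pm s_0\,i\partial\bar\partial\varphi\le\frac\tau2\Omega_j$. For $|s|\le s_0$, the probability measure $\nu_s$ proportional to $e^{sS_\varphi}\nu$ has Ricci form at least $\frac\tau2\Omega^{(n)}$. By Lemma 3.2,
$$\psi''(s)=\operatorname{Var}_{\nu_s}(S_\varphi)\le\frac{2n}{\tau}\,\sup|\bar\partial\varphi|^2_{\Omega_j}.$$
Integrating twice gives (5). **Q.E.D.**

We now symmetrize the tensor power of $\Phi$. For an $m$-tuple $\pi=(\pi_1,\dots,\pi_m)$ of permutations of $\{1,\dots,n\}$, set
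$$\Phi_\pi(x)=\prod_{a=1}^n\Phi\big(x_{1,\pi_1(a)},\dots,x_{m,\pi_m(a)}\big),\qquad\Phi_n=\frac1{(n!)^m}\sum_\pi\Phi_\pi .$$
For $m=2$, the function $n!\,\Phi_n$ is the permanent of the matrix $\big(\Phi(x_{1,a},x_{2,b})\big)$. Put
$$Z_n=\int_{M^n}\Phi_n^q\,dx,\qquad\nu_n=Z_n^{-1}\,\Phi_n^q\,dx .$$

**Lemma 3.4.** *The measure $\nu_n$ is a convex combination of admissible measures.*

**Proof.** Hypothesis (3) says that $-q\,i\partial\bar\partial\log\Phi\ge-(1-\tau)\Omega$. Each variable $x_{j,a}$ occurs in exactly one factor of $\Phi_\pi$. Therefore
$$-q\,i\partial\bar\partial\log\Phi_\pi\ge-(1-\tau)\,\Omega^{(n)}\qquad\text{for every }\pi. \tag{6}$$
Every $\Phi_\pi$ is $K$-invariant.

Suppose $q$ is a positive integer. Then $\Phi_n^q$ is the average of the products $\Phi_{\pi^1}\cdots\Phi_{\pi^q}$ over all $q$-tuples $(\pi^1,\dots,\pi^q)$. Averaging (6) over $\pi^1,\dots,\pi^q$ gives
$$\operatorname{Ric}\big(\Phi_{\pi^1}\cdots\Phi_{\pi^q}\,dx\big)\ge\Omega^{(n)}-(1-\tau)\Omega^{(n)}=\tau\Omega^{(n)} .$$
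So each product, once normalized, is admissible.

Suppose $q<0$. Let $b_\pi=\Phi_\pi/\sum_{\pi'}\Phi_{\pi'}$. Differentiating twice,
$$i\partial\bar\partial\log\Phi_n=\sum_\pi b_\pi\,i\partial\bar\partial\log\Phi_\pi+\sum_\pi b_\pi\,i\,\theta_\pi\wedge\bar\theta_\pi,\qquad\theta_\pi=\partial\log(\Phi_\pi/\Phi_n).$$
The last sum is non-negative and $-q>0$. Hence (6) also holds with $\Phi_n$ in place of $\Phi_\pi$, and $\nu_n$ itself is admissible. **Q.E.D.**

**Proposition 3.5.** *We have $Z_n^{1/n}\to c^{\,q}$ as $n\to\infty$.*

**Proof.** Fix Riemannian distances on the $X_j$, and let $\ell$ be a Lipschitz constant for $\log\Phi$ in each variable. For $\varepsilon>0$, let $U_n\subset M^n$ be the set of $x$ such that, for each $j$, the empirical measure $\frac1n\sum_a\delta_{x_{j,a}}$ is within Wasserstein ($W_1$) distance $\varepsilon$ of the invariant measure on $X_j$.

*The set $U_n$ has probability tending to $1$ under each of $dx$, $c^{-n}\Phi_n\,dx$ and $\nu_n$.* The Wasserstein distance metrizes weak convergence. So it suffices to show that $S_\varphi/n\to0$ in probability for each smooth $\varphi$ of mean zero.

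For $\nu_n$ this follows from Lemmas 3.3 and 3.4 and Markov's inequality. For $dx$ it is the law of large numbers. The measure $c^{-n}\Phi_n\,dx$ is the average of the measures $c^{-n}\Phi_\pi\,dx$. Under each of these, the points $x_{j,1},\dots,x_{j,n}$ are independent for fixed $j$, and are uniformly distributed because $\Phi$ is $K$-invariant. The law of large numbers applies again.

*The function $\Phi_n$ is almost constant on $U_n$.* Let $x,x'\in U_n$. For each $j$, their empirical measures are within distance $2\varepsilon$ of each other. By Birkhoff's theorem on doubly stochastic matrices, an optimal coupling of two such measures is given by a permutation. Since $\Phi_n$ is symmetric in $x_{j,1},\dots,x_{j,n}$, we may reorder $x'$ so that
$$\sum_a\operatorname{dist}(x_{j,a},x'_{j,a})\le2\varepsilon n\qquad\text{for each } j.$$
Then $|\log\Phi_\pi(x)-\log\Phi_\pi(x')|\le2m\ell\varepsilon n$ for every $\pi$. The same bound follows for $\log\Phi_n$.

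By the first step, the $dx$-average of $\Phi_n$ over $U_n$ is $(1+o(1))\,c^n$. By the second step,
$$\Big|\frac1n\log\Phi_n-\log c\Big|\le2m\ell\varepsilon+o(1)\qquad\text{on }U_n .$$
The first step also gives $Z_n=(1+o(1))\int_{U_n}\Phi_n^q\,dx$ and $\int_{U_n}dx\to1$. Therefore
$$\limsup_{n\to\infty}\Big|\frac1n\log Z_n-q\log c\Big|\le2|q|m\ell\varepsilon ,$$
and $\varepsilon$ is arbitrary. **Q.E.D.**

**Proof of Theorem 3.1.** Let $F(x)=\prod_{j,a}f_j(x_{j,a})$. For every $\pi$ we have $\int F\Phi_\pi\,dx=\Lambda(f_1,\dots,f_m)^n$. Hence
$$\Lambda(f_1,\dots,f_m)^n=\int_{M^n}\big(Fe^{-sS_\varphi/q}\big)\big(\Phi_ne^{sS_\varphi/q}\big)\,dx .$$
Apply Hölder's inequality if $q\ge2$, and the reverse Hölder inequality if $q<0$, in which case $0<p<1$. Raising to the power $q$ gives, in both cases,
$$\left(\frac{\Lambda(f_1,\dots,f_m)^n}{\|Fe^{-sS_\varphi/q}\|_p}\right)^q\le\int\Phi_n^q\,e^{sS_\varphi}\,dx\le Z_n\,e^{Cns^2}.$$
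The last step uses Lemmas 3.3 and 3.4. The denominator on the left equals
$$\big(\|e^{-s\varphi/q}f_1\|_p\,\|f_2\|_p\cdots\|f_m\|_p\big)^n.$$
Take $n$-th roots and let $n\to\infty$. Proposition 3.5 gives (4). **Q.E.D.**

**Remark 3.6.** The integrality of $q>0$ is used only in Lemma 3.4. For $m=2$, the product $\Phi_{\pi^1}\cdots\Phi_{\pi^q}$ is the Gibbs weight of a spin system on a $q$-regular bipartite multigraph. Lemma 3.3 says that the curvature condition prevents this system from breaking its $K$-symmetry, on every such graph.

## 4. The norms of the intertwining operators

We return to $X=G/P$.

**Theorem 4.1.** *Let $q$ be an integer $\ge2$ or a negative real number, and let $1/p+1/q=1$. Let $\lambda=\sum_{i\in I}\lambda_i\omega_i$ satisfy*
$$\lambda_i<1\qquad\text{and}\qquad0\le q\lambda_i\le r_i\qquad(i\in I).$$

*1) For all measurable $f_1,f_2\ge0$,*
$$\iint f_1(x)\,\Delta^{-\lambda}(x,y)\,f_2(y)\,dx\,dy\ \le\ c(\lambda)\,\|f_1\|_p\|f_2\|_p\qquad\text{if }q\ge2,$$
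*and the opposite inequality holds if $q<0$. The constants give equality. In particular, $\|A_\lambda\|_{L^p\to L^q}=c(\lambda)$ for $q\ge2$.*

*2) If $q\lambda_i<r_i$ for all $i$, then the constants are the only extremals with $0<\|f_1\|_p,\|f_2\|_p<\infty$.*

*3) If $q\lambda=2\rho_P$, then $(J_g^{1/p},J_{g^\dagger}^{1/p})$ is an extremal pair for every $g\in G$.*

**Proof.** 1) For $0<t<1$ and $0<\varepsilon<1$, consider the kernel
$$\Phi=\prod_{i\in I}(\Delta_i+\varepsilon)^{-t\lambda_i}$$
on $X\times\bar X$. It is smooth, positive and $K$-invariant. Since $q\lambda_i\ge0$, Lemma 2.3 gives
$$\operatorname{Ric}(\Phi^q\,dx\,dy)\ \ge\ \sum_{i\in I}(r_i-tq\lambda_i)\,\eta_i\ \ge\ (1-t)\,\Omega. \tag{7}$$
So Theorem 3.1 applies.

Let $\varepsilon\to0$ and $t\to1$. The kernels tend to $\Delta^{-\lambda}$ almost everywhere. If $q<0$, they are uniformly bounded. If $q\ge2$, they are bounded by $\Delta^{-\lambda}$, which is integrable by Proposition 2.2. Dominated convergence gives the inequality for bounded $f_1,f_2$, with constant $\iint\Delta^{-\lambda}=c(\lambda)$. Monotone convergence removes the boundedness assumption.

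2) Now we may take $t=1$. The first inequality in (7) gives (3) with $\tau=\min_i(1-q\lambda_i/r_i)>0$, independent of $\varepsilon$. Hence (4) passes to the limit, with the same $C$ and $s_0$. For an extremal pair it reads
$$\big(\|f_1\|_p\,/\,\|e^{-s\varphi/q}f_1\|_p\big)^q\le e^{Cs^2}\qquad(|s|\le s_0).$$
Both sides equal $1$ at $s=0$, so their derivatives agree there. This says that $\int\varphi f_1^p\,dx=0$. Since this holds for every smooth $\varphi$ of mean zero, $f_1$ is constant. By symmetry, so is $f_2$.

3) Apply Lemma 2.4 to the constants. **Q.E.D.**

**Remark 4.2.** When $q\lambda=2\rho_P$ and $q>0$, the exponent $p$ cannot be lowered. Let $g$ tend to infinity in $A$ along a regular direction. Then $J_g\to0$ almost everywhere while $\int J_g=1$, so $\|J_g^{1/p}\|_{p_1}\to0$ for every $p_1<p$. The same holds for $g^\dagger$. The bilinear form, however, keeps the value $c(\lambda)$.

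For $P=B$, the theorem can be stated on the group $N$. Let
$$\sigma(u)=\prod_i\langle u\dot w_0v_i,v_i\rangle,$$
which is a polynomial on $N$. Let $du$ be the Haar measure of Theorem 2.1.

**Corollary 4.3.** *For every integer $q\ge3$ and all $f_1,f_2\ge0$ on $N$,*
$$\iint_{N\times N}\frac{f_1(u)\,f_2(\tilde u)}{|\sigma(\tilde u^{-1}u)|^{4/q}}\,du\,d\tilde u\ \le\ \Big(\frac q{q-2}\Big)^{l}\,\|f_1\|_{L^p(N)}\|f_2\|_{L^p(N)} .$$
*The opposite inequality holds for every real $q<0$. Equality holds for $f_1=f_2=a^{-4\rho/p}$.*

**Proof.** Write $u\dot w_0\in k\,a(u)N$ and $\tilde u\dot w_0\in\tilde k\,a(\tilde u)N$. Applying $\dagger$ to the second relation gives
$$\tilde u^\dagger v_i=a(\tilde u)^{-w_0\omega_i}\,\tilde k\dot w_0^{-1}v_i .$$
Put $x=kT$ and $y=\tilde k\dot w_0^{-1}T$. Since $\langle\tilde u^{-1}u\dot w_0v_i,v_i\rangle=\langle u\dot w_0v_i,\tilde u^\dagger v_i\rangle$ and $-w_0\rho=\rho$, we get
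$$|\sigma(\tilde u^{-1}u)|^2=\Delta^\rho(x,y)\,a(u)^{2\rho}\,a(\tilde u)^{2\rho}.$$
By Theorem 2.1, $dx=a(u)^{-4\rho}du$ and $dy=a(\tilde u)^{-4\rho}d\tilde u$. Apply Theorem 4.1 with $\lambda=2\rho/q$ to the functions $a^{4\rho/p}f_1$ and $a^{4\rho/p}f_2$. The constant is $c(2\rho/q)=(1-2/q)^{-l}$. **Q.E.D.**

**Example 4.4.** For $SL(2,\mathbb C)$ we have $du=d^2z/\pi$. With Lebesgue measure, the constant for the kernel $|z-\tilde z|^{-4/q}$ becomes $\pi^{2/q}q/(q-2)$, in agreement with [Li].

For $SL(3,\mathbb C)$, let $u_1,u_2,u_3$ be the entries of $u\in N$ in positions $(1,2)$, $(2,3)$, $(1,3)$. Then $du$ is $2/\pi^3$ times Lebesgue measure, and $|\sigma(u)|=|u_3(u_3-u_1u_2)|$. So convolution with $|u_3(u_3-u_1u_2)|^{-4/q}$ on the complex Heisenberg group, with Lebesgue measure, has $L^p\to L^q$ norm
$$\Big(\frac{\pi^3}{2}\Big)^{2/q}\Big(\frac q{q-2}\Big)^3\qquad(q=3,4,5,\dots).$$
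An extremal is
$$\big[(1+|u_2|^2+|u_3|^2)(1+|u_1|^2+|u_3-u_1u_2|^2)\big]^{-2/p}.$$

**Example 4.5.** Let $X$ be the Grassmannian of $k$-planes in $\mathbb C^n$. Then $r=n$, and $\Delta(x,y)$ is the product of the squared cosines of the principal angles between $x$ and $y$. For every integer $q>n$, the operator with kernel $\Delta^{-n/q}$ has $L^p\to L^q$ norm
$$\prod_{a=1}^k\prod_{b=1}^{n-k}\frac{a+b-1}{a+b-1-n/q}.$$

**Question 4.6.** Does Theorem 4.1 hold for all real $q>2$? For $X=\mathbb{CP}^1$ it does, by [Li].

## 5. Three limiting cases

We first let $q\to\infty$.

**Corollary 5.1.** *Let $F_1,F_2$ be probability densities on $X$ of finite entropy. Then*
$$-\iint F_1(x)F_2(y)\log\Delta^{2\rho_P}(x,y)\,dx\,dy\ \le\ \int F_1\log F_1+\int F_2\log F_2+\sum_{\beta>0}\frac{(2\rho_P,\beta)}{(\rho,\beta)} .$$
*Equality holds for $F_1=F_2=1$. For $P=B$ the last term is $2\dim_{\mathbb C}X$.*

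**Proof.** Let $\Xi=F_1(x)F_2(y)\Delta^{2\rho_P}(x,y)$, and let $\mathbf E$ denote expectation for $F_1F_2\,dx\,dy$. Take an integer $q>\max r_i$. By Jensen's inequality, and Theorem 4.1 with $f_j=F_j^{1/p}$,
$$-\mathbf E\log\Xi\ \le\ q\log\mathbf E\,\Xi^{-1/q}\ \le\ q\log c(2\rho_P/q).$$
As $q\to\infty$, the right side tends to the stated sum over roots. Equality for the constants follows by differentiating $\iint\Delta^{-\lambda}=c(\lambda)$ at $\lambda=0$. **Q.E.D.**

Next we let $q\to0$ from below.

**Corollary 5.2.** *If $F_1,F_2\ge0$ are measurable and $F_1(x)F_2(y)\Delta^{2\rho_P}(x,y)\le1$ almost everywhere, then*
$$\int F_1\,dx\int F_2\,dx\le1 .$$
*Equality holds for $F_1=J_g$, $F_2=J_{g^\dagger}$.*

**Proof.** By truncation we may assume that the product $D$ of the two integrals is finite. We may also assume $D>0$. For $t>0$, apply Theorem 4.1 with $q=-1/t$, $\lambda=-2t\rho_P$ and $f_j=F_j^{1+t}$. This gives
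$$c(-2t\rho_P)\,D^{1+t}\le\iint F_1F_2\,\big(F_1F_2\Delta^{2\rho_P}\big)^t\le D .$$
Hence $D\le c(-2t\rho_P)^{-1/t}$. Since $1/c(-2t\rho_P)$ is a polynomial in $t$, the right side tends to $1$ as $t\to\infty$.

The pair $(J_g,J_{g^\dagger})$ satisfies the hypothesis by the identity in the proof of Lemma 2.4, and both functions have integral $1$. **Q.E.D.**

Finally we go to the first pole of the $c$-function. Let $P$ be maximal, with $I=\{i\}$ and $r=r_i$. For $0\le t<1$, let $\mu_t$ be the probability measure
$$c(t\omega_i)^{-1}\,\Delta_i^{-t}(x_0,y)\,dy .$$

By (1), the coordinates $z_j$ are independent under $\mu_t$. Their densities are proportional to $(1+|z_j|^2)^{-1-h_j}$, where $h_j=(\rho-t\omega_i)(\check\beta_j)$. As $t\to1$, the number $h_j$ tends to $0$ if $\beta_j=\alpha_i$, and has a positive limit otherwise.

Each map $k_j$ extends continuously to $\mathbb C$ with a circle added at infinity. Therefore $\mu_t$ converges weakly to a probability measure $\mu_1$. In the limit, the coordinate with $\beta_j=\alpha_i$ is uniform on that circle. By (2), $\mu_1$ is supported on the Schubert divisor $\{y:\Delta_i(x_0,y)=0\}$. It is invariant under the stabilizer of $x_0$ in $K$. So we can define a Radon transform by
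$$Rf(kx_0)=\int f(ky)\,d\mu_1(y).$$

**Corollary 5.3.** *For every continuous $f$ on $X$,*
$$\|Rf\|_r\le\|f\|_{r/(r-1)},$$
*with equality for the constants.*

**Proof.** The index $r$ is an integer. So Theorem 4.1 applies with $q=r$ and $\lambda=t\omega_i$, for every $0\le t<1$. The functions $c(t\omega_i)^{-1}A_{t\omega_i}f$ converge to $Rf$ pointwise and boundedly as $t\to1$. **Q.E.D.**

## 6. Appendix: Relation to star bodies

Keep $P$ maximal, and let $\mathcal C=Gv_i$ be the cone of highest weight vectors in $V_i$. It carries a $G$-invariant measure, homogeneous of degree $2r$. We normalize it so that the intersection of $\mathcal C$ with the unit ball has volume $1$.

Let $S_1,S_2\subset\mathcal C$ be bounded Borel sets, stable under multiplication by the non-zero complex numbers of modulus at most $1$. Their radial functions $\varrho_1,\varrho_2$ are functions on $X$. In polar coordinates, $\operatorname{vol}S_j=\int\varrho_j^{2r}\,dx$, and for $t<1$
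$$\int_{S_1}\!\int_{S_2}|\langle\xi,\zeta\rangle|^{-2t}\,d\xi\,d\zeta=\Big(\frac r{r-t}\Big)^2\iint\varrho_1(x)^{2(r-t)}\,\Delta_i^{-t}(x,y)\,\varrho_2(y)^{2(r-t)}\,dx\,dy .$$

Take $q=r/t$ in Theorem 4.1. Among pairs of sets with given volumes, balls minimize this integral when $t<0$. They maximize it when $r/t$ is an integer greater than $r$. Corollary 5.2 becomes
$$\operatorname{vol}(S)\operatorname{vol}(S^\circ)\le1,\qquad S^\circ=\{\zeta\in\mathcal C:\ |\langle\xi,\zeta\rangle|\le1\text{ for all }\xi\in S\}.$$

For $X=\mathbb{CP}^{n-1}$, the cone is $\mathbb C^n\setminus\{0\}$, and these statements belong to convex geometry. The case $t<0$ is the complex counterpart of the inequality of Lutwak and Zhang [LZ]; see Haberl [Ha] for complex inequalities of this kind. Corollary 5.3 is then the complex Busemann intersection inequality [KPZ]. For the real inequalities between those of Busemann and Lutwak–Zhang, see [APPS].

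Those arguments use the linear structure of the ambient space. The cones of decomposable $k$-vectors, of pure spinors, or of isotropic vectors are in general not linear spaces, and Theorem 3.1 treats them all in the same way.
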